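# Elementary Differences Between All Finite Levels of the $n$-r.e. and $n$-REA Degrees

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The notion of an r.e. set can be iterated in two classical ways. A set is *$n$-r.e.* if it has a computable approximation that starts with $\emptyset$ and changes at most $n$ times at each number. Following Jockusch and Shore [12], $\emptyset$ is *$0$-REA*, and $L\oplus U$ is *$(n+1)$-REA* when $L$ is $n$-REA and $U$ is r.e. in $L$. Write $\mathcal D_n$ and $\mathcal R_n$ for the partial orders of the Turing degrees of $n$-r.e. and $n$-REA sets. Both are closed under join, $\mathcal D_n\subseteq\mathcal R_n$, and $\mathcal D_1=\mathcal R_1$ is the structure of the r.e. degrees.

Soare and Stob [18], Cholak and Hinman [7], and Cholak and Gerdes [6] compared the levels of the REA hierarchy by asking when a properly $n$-REA set extends to a properly $(n+1)$-REA set. The last of these papers shows that the third level behaves differently from the first two. A more basic question, for either hierarchy, is whether the levels differ as partial orders.

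The first level is known to be exceptional. Elementary differences between $\mathcal D_1$ and $\mathcal D_2$ were found by Arslanov [2], by Downey [11], and by Cooper, Harrington, Lachlan, Lempp and Soare [8]. Downey proposed in 1989 that there are no differences beyond this point.

**Conjecture 1.1** ([11])**.** The structures $\mathcal D_n$, $n\ge2$, are all elementarily equivalent.

Arslanov, Kalimullin and Lempp refuted the first instance.

**Theorem 1.2** ([3])**.** $\mathcal D_2$ and $\mathcal D_3$ are not elementarily equivalent.

This left the higher levels open (see [16] for a survey of the subject). Kaddah [13] showed that an infimum in $\mathcal D_n$, $n\ge 2$, need not remain one in $\mathcal D_{n+1}$. Extending work of Yang and Yu [19], Cai, Shore and Slaman [5] showed that $\mathcal D_n$ is not a $\Sigma_1$-elementary substructure of $\mathcal D_m$ when $n<m$. These results concern the inclusion maps, and they do not rule out even an isomorphism. To our knowledge, no two of the structures $\mathcal D_n$ with $n\ge3$ have been distinguished.

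We distinguish all finite levels of both hierarchies by a single sequence of sentences.

**Definition 1.3.** Let $\mathcal C$ be $\mathcal D_n$ or $\mathcal R_n$, let $r\ge 2$, and let $\mathbf e_1,\dots,\mathbf e_r\in\mathcal C$. Put $\widehat{\mathbf e}_i=\bigvee_{j\ne i}\mathbf e_j$.

- The tuple is **independent** if, for each $i$, $\mathbf e_i\neq\mathbf 0$ and no nonzero element of $\mathcal C$ lies below both $\mathbf e_i$ and $\widehat{\mathbf e}_i$.
- The **support** of a degree $\mathbf y$ is $\operatorname{supp}(\mathbf y)=\{i:\mathbf y\not\le\widehat{\mathbf e}_i\}$.
- A degree $\mathbf a\in\mathcal C$ is a **staircase** over the tuple if $\mathbf a\le\mathbf e_1\vee\dots\vee\mathbf e_r$, $r\in\operatorname{supp}(\mathbf a)$, and the support of every $\mathbf y\le \mathbf a$ in $\mathcal C$ is a (possibly empty) initial segment of $\{1,\dots,r\}$.

Let $\sigma_r$ say that there is a staircase over every independent $r$-tuple.

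If $\mathbf 0$ and the joins are named by universally quantified variables, the hypothesis of $\sigma_r$ becomes a universal formula. So $\sigma_r$ is an $\forall\exists\forall$ sentence in the language $\{\le\}$.

**Theorem 1.4.** *For all $r\ge2$ and $n\ge1$,*
$$\mathcal D_n\models\sigma_r\iff\mathcal R_n\models\sigma_r\iff n\ge r.$$
*In particular, the structures $\mathcal D_n$ are pairwise elementarily inequivalent, and so are the structures $\mathcal R_n$.*

The proof rests on special tuples of r.e. sets that we call frames. Below a frame, each mind change of an approximation can be charged to one coordinate. As a result, each level of the hierarchy adds at most one step to a staircase, and $\sigma_r$ fails when $n<r$. Conversely, every independent tuple lies above a frame. Over that frame we build a staircase whose $r$ mind changes are permitted by the coordinates $r,r-1,\dots,1$, in that order. Independence makes it a staircase over the original tuple too, so the construction never has to approximate the given degrees.

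Several ingredients are classical. Frames are a many-set version of the contiguous degrees of Ladner and Sasso [15], developed further by Ambos-Spies [1] and Downey [10]. Charging changes to coordinates is Lachlan's splitting argument for weak truth table reducibility [14]. Lachlan sets are used to bound the height of a configuration in [3]. Flipping a number back and forth to restore computations is the standard method for building properly $n$-r.e. and $n$-REA sets, as in [9, 6].

Section 2 collects background and introduces frames. Section 3 reduces the theorem to two constructions, which are given in Section 4 and verified in Section 5.

## 2. Background

### 2.1. Notational Conventions

Our notation mostly follows [17]. We write $\Phi(X;z)$ for the value of the Turing functional $\Phi$ with oracle $X$ at $z$, and append $[s]$ to evaluate an expression at the start of stage $s$. A computation that converges within $s$ steps queries only numbers below $s$. A number *enters $X$ at stage $s$* if it lies in $X_{s+1}\setminus X_s$. Every approximation starts with $\emptyset$. A *large* number exceeds the current stage and all numbers used so far. Symmetric difference is written $\triangle$.

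A *wtt functional* $\Psi$ is a Turing functional with a partial computable bound on its use. It converges only where the bound is defined and respected. Thus, for r.e. $X$,
$$\Psi(X;z)[s]{\downarrow}=v\text{ for infinitely many }s\quad\Longrightarrow\quad\Psi(X;z){\downarrow}=v.\tag{1}$$

We fix $r\ge2$ throughout.

### 2.2. $n$-r.e. and $n$-REA Sets

Put $\mathcal D_0=\mathcal R_0=\{\mathbf 0\}$. Given a $k$-r.e. approximation to $Y$ with $k\ge1$, its **Lachlan set** is
$$L=\{\langle z,s\rangle:\text{the first change at }z\text{ occurs at stage }s,\text{ and }z\notin Y\}.$$
This set is computable from $Y$. It is $(k-1)$-r.e., since it only has to follow the changes after the first. Moreover, $z\in Y$ exactly when there is a first change at $z$, at a stage $s$ with $\langle z,s\rangle\notin L$. Hence $Y$ is r.e. in $L$, and induction gives $\mathcal D_k\subseteq\mathcal R_k$.

**Lemma 2.1.** *Every nonzero degree in $\mathcal R_n$ bounds a nonzero r.e. degree.*

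*Proof.* Write a set of that degree as $L\oplus U$, with $L$ an $(n-1)$-REA set and $U$ r.e. in $L$. If $L$ is computable, then $U$ is r.e. and noncomputable. Otherwise apply induction to $L$. ∎

We use two published theorems.

**Theorem 2.2** (Lachlan, Lerman, Thomason; see [17, IX.2])**.** *Every finite Boolean algebra embeds into the r.e. degrees preserving joins, meets and the least element.*

The atoms of such an embedding form an independent tuple in $\mathcal D_1$. By Lemma 2.1 this tuple is independent in every $\mathcal D_n$ and $\mathcal R_n$.

A set is *$\omega$-r.e.* if it has a computable approximation with a computably bounded number of changes. Every set wtt reducible to an r.e. set is $\omega$-r.e.

**Theorem 2.3** (Arslanov, LaForte and Slaman [4])**.** *A degree that contains both a $2$-REA set and an $\omega$-r.e. set contains a $2$-r.e. set.*

### 2.3. Frames

Given sets $E_i\subseteq\{x:x\equiv i \pmod r\}$ for $1\le i\le r$, write
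$$E_S=\bigcup_{i\in S}E_i,\qquad E=E_{\{1,\dots,r\}},\qquad \widehat E_i=E\setminus E_i .$$
The degree of $E_S$ is the join of the degrees of the $E_i$ with $i\in S$.

**Definition 2.4.** Such a tuple is a **frame** if each $E_i$ is r.e. and noncomputable and, for every $S\subseteq\{1,\dots,r\}$ and every set $Y$,
$$Y\le_T E_S\ \Longrightarrow\ Y\le_{wtt}E_S .$$

**Lemma 2.5.** *Let $E_1,\dots,E_r$ be a frame, let $Y\le_TE$, and let $(Y_s)$ be an $X$-computable approximation to $Y$. There is an $X$-computable approximation $(Y^*_s)$ to $Y$, with at most as many changes at each number, whose changes can be $X$-computably charged to the indices $1,\dots,r$ so that the following holds. For each $j$, the oracle $E_j\oplus X$ computes from $z$ the finite set of stages at which a change at $z$ is charged to $j$.*

*Proof.* Write $Y=\Gamma(E)$ with computable use bound $\gamma$. Using $X$, find stages $t_0<t_1<\cdots$ such that
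$$\Gamma(E;z)[t_s]{\downarrow}=Y_{t_s}(z)\quad\text{for all }z<s.$$
Let $Y^*_s=Y_{t_s}\cap[0,s)$. This does not increase the number of changes at any $z$.

Suppose $Y^*_s(z)\ne Y^*_{s+1}(z)$. If $s=z$, charge this change to $1$. Otherwise $s>z$, and some $E_j$ changes below $\gamma(z)$ between $t_s$ and $t_{s+1}$. Charge the change to the least such $j$.

With oracle $E_j\oplus X$, find $s>z$ such that $E_{j,t_s}\restriction\gamma(z)=E_j\restriction\gamma(z)$. No change at $z$ from stage $s$ on is charged to $j$. ∎

**Lemma 2.6.** *Let $E_1,\dots,E_r$ be a frame, and let $(\mathcal C_k)$ be either of the hierarchies $(\mathcal D_k)$ and $(\mathcal R_k)$. If $k\ge1$, $\mathbf y\in\mathcal C_k$ and $\mathbf y\le\deg E$, then there are $\mathbf l\in\mathcal C_{k-1}$ and $\mathbf y_1,\dots,\mathbf y_r\in\mathcal C_k$ with*
$$\mathbf l\le\mathbf y=\mathbf y_1\vee\dots\vee\mathbf y_r\qquad\text{and}\qquad\mathbf y_j\le\deg E_j\vee\mathbf l\ \text{ for each } j.$$

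*Proof.* First let $Y\in\mathbf y$ be $k$-r.e. Apply Lemma 2.5 with $X=\emptyset$, and let $L$ be the Lachlan set of the resulting approximation. Let $Y^j$ consist of the $z\in Y$ whose first change is charged to $j$.

The sets $Y^j$ are $k$-r.e. and partition $Y$. Each is computable from $Y$, because the first change at a member of $Y$ can be found by waiting. The oracle $E_j$ decides whether $z$ has a first change charged to $j$, and finds its stage if so. In that case $L$ decides whether $z\in Y$. Thus $Y^j\le_TE_j\oplus L$, and we take $\mathbf l=\deg L$ and $\mathbf y_j=\deg Y^j$.

For the REA hierarchy, let $L\oplus U\in\mathbf y$, where $L$ is $(k-1)$-REA and $U$ is r.e. in $L$. Apply Lemma 2.5, with $X=L$, to an $L$-computable enumeration of $U$. Let $U^j$ consist of the numbers whose single change is charged to $j$. The sets $U^j$ are r.e. in $L$ and partition $U$. Each is computable both from $L\oplus U$ and from $E_j\oplus L$. Take $\mathbf l=\deg L$ and $\mathbf y_j=\deg(L\oplus U^j)$. ∎

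## 3. Construction Overview

We need two constructions. The first produces frames below arbitrary noncomputable r.e. sets.

**Proposition 3.1.** *For any noncomputable r.e. sets $V_1,\dots,V_r$, there is a frame $E_1,\dots,E_r$ with $E_i\le_TV_i$ for each $i$.*

We obtain $E_i\le_TV_i$ by permitting, and meet the requirements
$$\begin{aligned}
\mathscr P_{i,e}&:\quad \omega\setminus E_i\ne W_e,\\
\mathscr N_{S,e}&:\quad \Phi_e(E_S)\text{ total}\ \Longrightarrow\ \Phi_e(E_S)\le_{wtt}E_S .
\end{aligned}$$

The second produces the staircase.

**Proposition 3.2.** *Let $E_1,\dots,E_r$ be a frame with $E_i\not\le_T\widehat E_i$ for each $i$. There is an $r$-r.e. set $A\le_TE$ such that*

1. *$A\not\le_{wtt}\widehat E_r$, and*
2. *if $1\le i<r$, $Y\le_TA$ and $Y\le_{wtt}\widehat E_i$, then $Y\le_T\widehat E_{i+1}$.*

Here the requirements, for Turing functionals $\Phi$, wtt functionals $\Psi$ and $1\le i<r$, are
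$$\begin{aligned}
\mathscr Q_\Psi&:\quad A\ne\Psi(\widehat E_r),\\
\mathscr R_{i,\Phi,\Psi}&:\quad \Phi(A)=\Psi(\widehat E_i)\text{ total}\ \Longrightarrow\ \Phi(A)\le_T\widehat E_{i+1}.
\end{aligned}$$

The next two lemmas connect these propositions with $\sigma_r$. The first says that a staircase over a frame needs $r$ levels.

**Lemma 3.3.** *Let $\mathcal C$ be $\mathcal D_n$ or $\mathcal R_n$ with $1\le n<r$, and let $\mathbf e_1,\dots,\mathbf e_r$ be the degrees of a frame. Then $\mathcal C$ has no staircase over this tuple.*

*Proof.* Suppose $\mathbf a$ is one, and let $(\mathcal C_k)$ be the hierarchy with $\mathcal C_n=\mathcal C$. Supports are monotone, the support of a join is the union of the supports, and $\operatorname{supp}(\mathbf e_j)\subseteq\{j\}$.

We show by induction on $k\le n$ that every $\mathbf y\le\mathbf a$ in $\mathcal C_k$ has support contained in $\{1,\dots,k\}$. This is clear for $k=0$. For $k\ge1$, take $\mathbf l$ and $\mathbf y_1,\dots,\mathbf y_r$ from Lemma 2.6. The induction hypothesis applies to $\mathbf l$, so
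$$\operatorname{supp}(\mathbf y_j)\subseteq\{j\}\cup\operatorname{supp}(\mathbf l)\subseteq\{j\}\cup\{1,\dots,k-1\}.$$
Thus $\operatorname{supp}(\mathbf y_j)$ has at most $k$ elements. It is an initial segment, because $\mathbf y_j\in\mathcal C$ and $\mathbf y_j\le\mathbf a$. So it is contained in $\{1,\dots,k\}$. Taking the union over $j$ completes the induction.

In particular $\operatorname{supp}(\mathbf a)\subseteq\{1,\dots,n\}$, which contradicts $r\in\operatorname{supp}(\mathbf a)$. ∎

The second lemma lets us replace an arbitrary independent tuple by a frame below it.

**Lemma 3.4.** *Let $\mathcal C$ be $\mathcal D_n$ or $\mathcal R_n$ with $n\ge 1$, let $\mathbf e_1,\dots,\mathbf e_r$ be independent in $\mathcal C$, and let $E_1,\dots,E_r$ be a frame with $\deg E_j\le\mathbf e_j$ for each $j$. If $\deg Y\in\mathcal C$, $Y\le_TE$ and $\deg Y\le\widehat{\mathbf e}_i$, then $Y\le_{wtt}\widehat E_i$.*

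*Proof.* First consider a $2$-r.e. set $D\le_TE$ with $\deg D\le\widehat{\mathbf e}_i$. Apply Lemma 2.5 with $X=\emptyset$, and let $D^j(z)$ be the parity of the number of changes at $z$ charged to $j$. Each $D^j$ is $2$-r.e. and computable from $E_j$, and
$$D=D^1\triangle\cdots\triangle D^r .$$
Solving for $D^i$ gives $D^i\le_TD\oplus\widehat E_i$. So $\deg D^i$ lies below both $\mathbf e_i$ and $\widehat{\mathbf e}_i$. By independence and Lemma 2.1, $D^i$ is computable. Hence $D\le_T\widehat E_i$.

Next we show by induction on $k$ that every $k$-REA set $Y\le_TE$ with $\deg Y\le\widehat{\mathbf e}_i$ is computable from $\widehat E_i$. The case $k=0$ is trivial. Otherwise write $Y=L\oplus U$, with $L$ a $(k-1)$-REA set and $U$ r.e. in $L$. By induction $L\le_T\widehat E_i$, so $Z=\widehat E_i\oplus U$ has $2$-REA degree. Since $Z\le_TE$, the frame property makes $Z$ an $\omega$-r.e. set. By Theorem 2.3, $Z$ is Turing equivalent to a $2$-r.e. set. As $\deg Z\le\widehat{\mathbf e}_i$, the first paragraph gives $Z\le_T\widehat E_i$. Hence $Y\le_T\widehat E_i$.

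Since $\mathcal C\subseteq\mathcal R_n$, this proves $Y\le_T\widehat E_i$ for every $Y$ as in the statement. The frame property turns this into a wtt reduction. ∎

### 3.1. Overview of $\mathscr P_{i,e}$ and $\mathscr N_{S,e}$

We meet $\mathscr P_{i,e}$ by appointing followers until $V_i$ permits one that lies in $W_e$. For $\mathscr N_{S,e}$ we use a tree of guesses about totality. Once $\Phi_e(E_S;z)$ has been seen to converge at an expansionary stage, any follower appointed later either stays above its use or is discarded by the next such stage. Only the earlier followers can then matter, and they provide a computable use bound.

### 3.2. Overview of $\mathscr Q_\Psi$ and $\mathscr R_{i,\Phi,\Psi}$

The **rank** of a number $m$ at a given stage is $r$ minus the number of times $A(m)$ has changed so far. The construction obeys the following rule.

**Rule 3.5.** $A(m)$ may change at stage $s$ only if $m$ has rank $i\ge1$ and some $k\le m$ enters $E_i$ at stage $s$.

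This rule makes $A$ an $r$-r.e. set computable from $E$.

The module for $\mathscr Q_\Psi$ diagonalizes with fresh numbers, which have rank $r$. The module for $\mathscr R_{i,\Phi,\Psi}$ watches the changes permitted by $E_{i+1}$. If these eventually stop affecting $\Phi(A)$, then $\widehat E_{i+1}$ computes $\Phi(A)$. Whenever they do affect it, the numbers involved now have rank $i$, and changing them back would force $\Phi(A)$ to revert. The module reserves these numbers and changes them back when $E_i$ permits.

If $\Psi(\widehat E_i)$ kept up with infinitely many such reservations, then $\widehat E_i$ would compute $E_i$. So each module acts finitely often, and the requirements combine by finite injury.

## 4. Full Construction

### 4.1. The Frame

List the $\mathscr P$ requirements and the $\mathscr N$ requirements effectively. A node $\alpha\in2^{<\omega}$ of length $k$ is assigned the $k$-th requirement of each list. It has *higher priority* than $\beta$ if it is a proper initial segment of $\beta$ or lies to the left of $\beta$, where $0$ is left of $1$.

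A node assigned $\mathscr P_{i,e}$ holds finitely many followers. A follower is *realized* once it appears in $W_e$. To *initialize* a node is to discard its followers.

**Procedure 4.1** (stage $s$)**.**

*Step 1.* Check whether some node $\alpha$, assigned $\mathscr P_{i,e}$, has a realized follower $x$ such that a number below $x$ enters $V_i$ at stage $s$. If so, take the highest priority such $\alpha$ and enumerate its least such $x$ into $E_i$. Declare $\alpha$ permanently *finished*, initialize $\alpha$ and all nodes of lower priority, and end the stage.

*Step 2.* Define a node $\delta_s$ of length $s$ by recursion. Suppose $\beta=\delta_s\restriction k$ is assigned $\mathscr N_{S,e}$. Let $\ell(\beta,s)$ be the greatest $\ell\le s$ such that $\Phi_e(E_S;z)[s]{\downarrow}$ for all $z<\ell$. Put $\delta_s(k)=0$ if $\ell(\beta,s)>\ell(\beta,t)$ for every $t<s$ with $\beta0\preceq\delta_t$. Otherwise put $\delta_s(k)=1$. Initialize all nodes to the right of $\delta_s$.

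*Step 3.* If some unfinished $\alpha\preceq\delta_s$ has no unrealized follower, take the shortest one, and let $\mathscr P_{i,e}$ be its requirement. Appoint a large follower $x\equiv i\pmod r$ for $\alpha$, and initialize all nodes of lower priority.

A node *acts* when it appoints or enumerates a follower.

### 4.2. The Staircase

Fix a frame as in Proposition 3.2, and enumerate $E$ so that at most one number enters at each stage. List the $\mathscr Q$ and $\mathscr R$ requirements in a single priority order of type $\omega$. To treat them together, give $\mathscr Q_\Psi$ the index $i=r$ and let its $\Phi$ be the identity functional.

The module for a requirement keeps a finite list
$$(F_0,z_0,u_0),\dots,(F_{q-1},z_{q-1},u_{q-1}),$$
which is initially empty. Its **bound** $b$ is the maximum of $q$ and all the numbers $u_k$ on its own list and on the lists of higher priority modules.

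**Definition 4.2.** A **switch** for the module at stage $s$ is a triple $(F,z,u)$ such that

- $F$ is a nonempty set of numbers of rank $i$, all strictly between $b$ and $u$, and
- $\Phi(A_s\restriction u;z)$ and $\Phi((A_s\triangle F)\restriction u;z)$ converge to different values.

For an $\mathscr R$ module, a switch is **available** if $z,u\le s$ and both computations converge within $s$ steps. For a $\mathscr Q$ module, the switch $(\{m\},m,m+1)$ with $m$ large is always available.

The module **requires attention** at stage $s$ if either

- **(a)** some $k<q$ enters $E_i$ at stage $s$, or
- **(b)** $\Psi(\widehat E_i;z_k)[s]{\downarrow}=\Phi(A_s;z_k)$ for every $k<q$, and a switch is available.

Lemma 5.3 shows that the computations $\Phi(A_s;z_k)$ in (b) always converge, so these conditions are decidable.

**Procedure 4.3** (stage $s$)**.** If one of the first $s$ modules requires attention, the one of highest priority acts as follows.

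*Step 1.* If (a) holds, *flip* entry $k$ by setting $A_{s+1}=A_s\triangle F_k$. Keep entries $0,\dots,k$ and delete the rest. If (a) fails, append the least available switch to the list.

*Step 2.* Empty the lists of all lower priority modules.

We start with $A_0=\emptyset$, and $A$ changes only through flips.

## 5. Verification

### 5.1. The Frame

Each enumeration in Procedure 4.1 reduces the finite number of followers. So $\delta_s$ is defined at infinitely many stages. Let $f$ be the leftmost path each of whose initial segments is extended by $\delta_s$ infinitely often.

**Lemma 5.1.** *For each $\alpha\prec f$, there is a stage after which $\delta_s$ is never to the left of $\alpha$, and neither $\alpha$ nor any node of higher priority acts. The $\mathscr P$ requirement of $\alpha$ is met.*

*Proof.* Use induction on the length of $\alpha$. There are only finitely many stages at which $\delta_s$ is left of $\alpha$. Nodes left of $\alpha$ appoint followers only at those stages, so together they act finitely often. Proper initial segments of $\alpha$ act finitely often by induction. Choose $s_0$ beyond all these stages and actions, and let $\alpha$ be assigned $\mathscr P_{i,e}$.

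If $\alpha$ is ever finished, it never acts again, and $E_i\cap W_e\ne\emptyset$. Suppose it is never finished. Then no follower it holds after $s_0$ is discarded.

If $\alpha$ appoints infinitely many followers after $s_0$, they are all eventually realized. Once such a follower $x$ is realized, $V_i\restriction x$ cannot change, since otherwise $\alpha$ would enumerate a follower. This makes $V_i$ computable, a contradiction.

Hence $\alpha$ acts finitely often. As it is visited infinitely often, it has a permanent follower that is never realized. That follower lies in neither $E_i$ nor $W_e$. ∎

**Lemma 5.2.** *Every $\mathscr N_{S,e}$ is met.*

*Proof.* Let $\beta\prec f$ be assigned this requirement, and suppose $\Phi_e(E_S)$ is total. Then $\ell(\beta,s)\to\infty$, so $\beta0\prec f$. Let $s_0$ be the stage given by Lemma 5.1 for $\beta0$. Call a stage $s>s_0$ *good* if $\beta0\preceq\delta_s$. Nothing is enumerated at a good stage.

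Given $z$, let $s(z)$ be the first good stage with $\ell(\beta,s(z))>z$. Then $\Phi_e(E_S;z)[t]$ converges at every good $t\ge s(z)$. Let $h(z)$ be the least number exceeding all followers appointed before stage $s(z)$. The function $h$ is computable.

Using $E_S\restriction h(z)$, find a good $t\ge s(z)$ with
$$E_{S,t}\restriction h(z)=E_S\restriction h(z).$$
It suffices to show that the computation $\Phi_e(E_S;z)[t]$ is correct.

Suppose instead that a follower $x$ of some node $\alpha$ later enters $E_S$ below its use. Then $x\ge h(z)$, so $x$ was appointed at a stage $v\ge s(z)$. Also $v<x<t$. Since $\alpha$ acts after $s_0$, it does not have higher priority than $\beta0$. Since $x$ survives stage $t$, the node $\alpha$ is not to the right of $\beta0$. Thus $\beta0\preceq\alpha$, and $v$ is good. So $\Phi_e(E_S;z)[v]$ converges, with use at most $v<x$.

No number smaller than $x$ enters $E$ between stages $v$ and $t$. Indeed, such a number would already be a follower at the end of stage $v$. It would therefore belong to $\alpha$ or to a node of higher priority, and its enumeration would discard $x$.

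The computation at $t$ is thus the same as the one at $v$, whose use is below $x$. This is a contradiction. ∎

*Proof of Proposition 3.1.* Lemmas 5.1 and 5.2 show that $E_1,\dots,E_r$ is a frame. A number $x$ enters $E_i$ only when $V_i\restriction x$ changes, so $E_i\le_TV_i$. ∎

### 5.2. The Staircase

**Lemma 5.3.** *While an entry $(F_k,z_k,u_k)$ remains on a list, $A\restriction u_k$ changes only if that entry is flipped, and this happens at most once. The value $\Phi(A_s;z_k)$ is defined throughout this period and changes exactly at the flip. Rule 3.5 is obeyed.*

*Proof.* An action by a higher priority module deletes the entry. So does a flip of an earlier entry on the same list. Any later entry on that list, and any entry on a lower priority list, was appended while this entry was present. Its set therefore lies above $u_k$. The entry itself is flipped only when $k$ enters $E_i$. The first two claims now follow from Definition 4.2.

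In particular, the members of $F_k$ still have rank $i$ when the entry is flipped. They all exceed $k$, because the bound was at least $k$ when the entry was appended. This gives Rule 3.5. ∎

**Lemma 5.4.** *Every module acts finitely often.*

*Proof.* Suppose not, and consider the highest priority module that acts infinitely often. Let $i,\Phi,\Psi$ be its parameters, and choose $s_0$ beyond all actions of higher priority modules.

Once we are past $s_0$ and $E_i\restriction(k+1)$ has settled, no entry numbered $k$ or less is flipped or deleted. From then on, while the list has length at most $k$, every action lengthens it. Hence each position on the list eventually holds a permanent entry, and the module appends entries infinitely often. By condition (b), Lemma 5.3 and (1), every permanent entry satisfies
$$\Psi(\widehat E_i;z_k){\downarrow}=\Phi(A;z_k).\tag{2}$$

We now compute $E_i$ from $\widehat E_i$. Given $x$, search for a stage $t>s_0$ at whose start the list has more than $x$ entries, and those entries satisfy
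$$\Psi(\widehat E_i;z_k){\downarrow}=\Phi(A_t;z_k)\qquad\text{for all }k\le x.$$
The computations on the left use the true oracle $\widehat E_i$. This condition is r.e. in $\widehat E_i$, and by (2) the search succeeds.

We claim that no number $k\le x$ enters $E_i$ at stage $t$ or later. Otherwise take the least such $k$. The entry in position $k$ at stage $t$ is never deleted, so it is permanent. It is flipped when $k$ enters $E_i$. Lemma 5.3 then gives
$$\Phi(A;z_k)\ne\Phi(A_t;z_k)=\Psi(\widehat E_i;z_k),$$
contradicting (2).

Thus $E_i(x)=E_{i,t}(x)$. This shows $E_i\le_T\widehat E_i$, contrary to the hypothesis of Proposition 3.2. ∎

**Lemma 5.5.** *Every $\mathscr Q$ and $\mathscr R$ requirement is met.*

*Proof.* Fix a requirement with parameters $i,\Phi,\Psi$, and suppose $Y=\Phi(A)=\Psi(\widehat E_i)$ is total. By Lemma 5.4, its list and its bound $b$ are eventually constant, and it eventually stops requiring attention. The equalities in (b) hold at all sufficiently late stages. Therefore no switch is available at any sufficiently late stage.

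For a $\mathscr Q$ module this is impossible, so $A\ne\Psi(\widehat E_r)$.

Now let $i<r$, and fix a stage $s_1$ after which $A\restriction(b+1)$ never changes. Given $z$, use the oracle $\widehat E_{i+1}$ to find $t>s_1$ such that $\Phi(A;z)[t]$ converges with some use $u$, and
$$\widehat E_{i+1,t}\restriction u=\widehat E_{i+1}\restriction u .$$
Such a stage exists because $\Phi(A)$ is total. We claim that $\Phi(A;z)[t]=Y(z)$.

By Rule 3.5, a number below $u$ can change at stage $t$ or later only while it has rank $i+1$. It can therefore change at most once, after which it has rank $i$ forever. So
$$F=\{m<u:A(m)\ne A_t(m)\}$$
consists of numbers greater than $b$ whose final rank is $i$. Also $(A\triangle F)\restriction u=A_t\restriction u$.

Suppose $\Phi(A;z)[t]\ne Y(z)$. Then $F$ is nonempty. Choose $u'\ge u$ bounding the use of $\Phi(A;z)$. The triple $(F,z,u')$ is an available switch at every sufficiently late stage, a contradiction. This proves the claim, and hence $Y\le_T\widehat E_{i+1}$. ∎

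*Proof of Proposition 3.2.* By Lemma 5.3, Rule 3.5 holds, so $A$ is $r$-r.e. and computable from $E$. Lemma 5.5 gives properties 1 and 2. ∎

### 5.3. Putting It Together

**Theorem 1.4.** *For all $r\ge2$ and $n\ge1$,*
$$\mathcal D_n\models\sigma_r\iff\mathcal R_n\models\sigma_r\iff n\ge r.$$
*In particular, the structures $\mathcal D_n$ are pairwise elementarily inequivalent, and so are the structures $\mathcal R_n$.*

*Proof.* Let $\mathcal C$ be $\mathcal D_n$ or $\mathcal R_n$.

Suppose $n<r$. By Theorem 2.2 and Lemma 2.1, there are r.e. sets $V_1,\dots,V_r$ whose degrees are independent in $\mathcal C$. Proposition 3.1 gives a frame with $E_i\le_TV_i$. Its degrees are again independent, because they are nonzero and lie below those of the $V_i$. By Lemma 3.3 there is no staircase over them in $\mathcal C$. So $\sigma_r$ fails.

Suppose $n\ge r$, and let $\mathbf e_1,\dots,\mathbf e_r$ be independent in $\mathcal C$. By Lemma 2.1 and Proposition 3.1, there is a frame with $\deg E_i\le\mathbf e_i$ for each $i$. Independence gives $E_i\not\le_T\widehat E_i$. Let $A$ be given by Proposition 3.2 and put $\mathbf a=\deg A$. Then $\mathbf a\in\mathcal D_r\subseteq\mathcal C$ and $\mathbf a\le\mathbf e_1\vee\dots\vee\mathbf e_r$.

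If $\mathbf a\le\widehat{\mathbf e}_r$, then Lemma 3.4 gives $A\le_{wtt}\widehat E_r$, contrary to Proposition 3.2. Thus $r\in\operatorname{supp}(\mathbf a)$.

Let $\mathbf y=\deg Y\le\mathbf a$ belong to $\mathcal C$, and suppose $i<r$ is not in its support. Lemma 3.4 gives $Y\le_{wtt}\widehat E_i$. Proposition 3.2 then gives $Y\le_T\widehat E_{i+1}$, so $\mathbf y\le\widehat{\mathbf e}_{i+1}$ and $i+1$ is not in the support either. Hence $\operatorname{supp}(\mathbf y)$ is an initial segment. So $\mathbf a$ is a staircase, and $\sigma_r$ holds.

Finally, if $n<m$, then $\sigma_{n+1}$ is false in $\mathcal D_n$ and $\mathcal R_n$, and true in $\mathcal D_m$ and $\mathcal R_m$. ∎

## References

1. K. Ambos-Spies, Contiguous r.e. degrees, in *Computation and Proof Theory*, Lecture Notes in Math. 1104, Springer, 1984, 1–37.
2. M. M. Arslanov, Structural properties of the degrees below $\mathbf 0'$, *Dokl. Akad. Nauk SSSR* 283 (1985), 270–273.
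3. M. M. Arslanov, I. Sh. Kalimullin and S. Lempp, On Downey's conjecture, *J. Symbolic Logic* 75 (2010), 401–441.
4. M. M. Arslanov, G. L. LaForte and T. A. Slaman, Relative enumerability in the difference hierarchy, *J. Symbolic Logic* 63 (1998), 411–420.
5. M. Cai, R. A. Shore and T. A. Slaman, The $n$-r.e. degrees: undecidability and $\Sigma_1$ substructures, *J. Math. Logic* 12 (2012).
6. P. Cholak and P. Gerdes, Extending properly $n$-REA sets, arXiv preprint, 2021.
7. P. Cholak and P. G. Hinman, Iterated relative recursive enumerability, *Arch. Math. Logic* 33 (1994), 321–346.
8. S. B. Cooper, L. Harrington, A. H. Lachlan, S. Lempp and R. I. Soare, The d.r.e. degrees are not dense, *Ann. Pure Appl. Logic* 55 (1991), 125–151.
9. S. B. Cooper, S. Lempp and P. Watson, Weak density and cupping in the d-r.e. degrees, *Israel J. Math.* 67 (1989), 137–152.
10. R. G. Downey, $\Delta^0_2$ degrees and transfer theorems, *Illinois J. Math.* 31 (1987), 419–427.
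11. R. G. Downey, D.r.e. degrees and the nondiamond theorem, *Bull. London Math. Soc.* 21 (1989), 43–50.
12. C. G. Jockusch, Jr. and R. A. Shore, Pseudo-jump operators II: transfinite iterations, hierarchies and minimal covers, *J. Symbolic Logic* 49 (1984), 1205–1236.
13. D. Kaddah, Infima in the d.r.e. degrees, *Ann. Pure Appl. Logic* 62 (1993), 207–263.
14. A. H. Lachlan, Embedding nondistributive lattices in the recursively enumerable degrees, in *Conference in Mathematical Logic, London '70*, Lecture Notes in Math. 255, Springer, 1972, 149–177.
15. R. E. Ladner and L. P. Sasso, Jr., The weak truth table degrees of recursively enumerable sets, *Ann. Math. Logic* 8 (1975), 429–448.
16. S. Lempp, A survey of results on the d.c.e. and $n$-c.e. degrees, https://people.math.wisc.edu/~slempp/papers/kazansurvey.pdf.
17. R. I. Soare, *Recursively Enumerable Sets and Degrees*, Springer, 1987.
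18. R. I. Soare and M. Stob, Relative recursive enumerability, in *Proceedings of the Herbrand Symposium*, North-Holland, 1982, 299–324.
19. Y. Yang and L. Yu, On $\Sigma_1$-structural differences among finite levels of the Ershov hierarchy, *J. Symbolic Logic* 71 (2006), 1223–1236.
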